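\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
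\newtheorem{definition}[subsection]{Definition}
\newtheorem*{remark}{Remark}

\title[Tate periods and refined exceptional zeros]{Tate periods, Hecke algebras and the refined exceptional zero conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the $\ell$-part of the refined exceptional zero formula of Mazur and Tate for modular elliptic curves over totally real fields, for odd primes $\ell$ with large residual image. Any number of split multiplicative primes is allowed, with tame or wild ramification. We obtain the formula with the Tamagawa numbers cleared from the denominator in general, and in its sharp form when no Tate period is an $\ell$-th power.
\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to compute the leading terms of the modular elements of an elliptic curve over a totally real field $F$, when their vanishing is caused by primes of split multiplicative reduction. Over $\Q$ the answer was conjectured by Mazur and Tate \cite{MT}, as a refinement of the exceptional zero conjecture of \cite{MTT}.

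To recall their conjecture, take $F=\Q$ for the moment. Let $E$ be an elliptic curve, and let $M$ be an integer with $r$ prime factors, all of split multiplicative reduction. For $p\mid M$ let $q_p\in\Q_p^\times$ be the Tate period and put $n_p=\ord_p(q_p)$. The modular symbols of $E$ define an element $\theta_M=\sum_{a\in(\Z/M)^\times}[a/M]\sigma_a$ in the group ring of $(\Z/M)^\times/\pm1$. Conjecture 6 of \cite{MT} asserts that
\begin{equation}\label{MTconj}
\theta_M\equiv\frac{[0]}{\prod_{p\mid M}n_p}\prod_{p\mid M}(\sigma(q_p)-1)
\end{equation}
modulo the $(r+1)$-st power of the augmentation ideal, over any ring containing the rational numbers which appear. Here $\sigma$ is the reciprocity map. The $p$-adic $L$-function sees only $\log_p(q_p)$, whereas (\ref{MTconj}) also involves the residue of $q_p/p^{n_p}$ modulo $p$. This tame information is lost if one multiplies the congruence by an uncontrolled integer, so it cannot be recovered from identities in characteristic zero.

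The statement for $p$-adic $L$-functions was proved by Greenberg and Stevens \cite{GS}, and over totally real fields by Mok \cite{Mok} and Spie\ss\ \cite{Sp} (see also \cite{BDJ,GR}). The first results on the tame part of (\ref{MTconj}) are due to de Shalit \cite{dS}, for curves of prime conductor, and Lecouturier \cite{Le} treated Eisenstein primes in that setting. Bullach and Honnor \cite{BH} have proved a large part of the Mazur--Tate conjectures over $\Q$, including congruences for leading terms, by means of Kato's Euler system. Over totally real fields, Bergunde and Gehrmann proved that the modular elements vanish to the expected order \cite{BG1}, and they expressed leading terms through automorphically defined periods \cite{BG2}. For anticyclotomic extensions of CM fields they compare these with Tate periods using $p$-adic uniformisation. As far as we know, the tame part of (\ref{MTconj}) has remained open for $F\ne\Q$.

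Our results are as follows.

\subsection{Leading terms}
Let $E/F$ be a modular elliptic curve and $S$ a set of $r$ primes of split multiplicative reduction, with Tate periods $q_\p$ of valuation $n_\p$. Let $\ell$ be a prime satisfying
\begin{equation}\tag{H}\label{hyp}
\text{\parbox{0.8\textwidth}{$\ell$ is odd, $E[\ell]$ is irreducible, and if $F\neq\Q$ the image of $\Gal(\overline F/F)$ in $\mathrm{Aut}(E[\ell])$ is not solvable.}}
\end{equation}
Let $\Psi$ be a homomorphism from a narrow ray class group of $F$, of modulus divisible by the primes in $S$, to a finite abelian group $\Gamma$. It has a modular element $\Theta\in\Z_\ell[\Gamma]$. Let $\Theta'$ be the modular element of the quotient of $\Gamma$ by the decomposition groups at $S$, with $S$ removed from the modulus. We prove (Theorem \ref{main}) that
$$\Big(\prod_{\p\in S}n_\p\Big)\Theta\equiv\Theta'\prod_{\p\in S}(\Psi(q_\p)-1)$$
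modulo an ideal contained in the $(r+1)$-st power of the augmentation ideal. If no $q_\p$ is an $\ell$-th power in $F_\p$, we prove moreover that $\Theta'$ is divisible by $\prod n_\p$, and that the congruence still holds after dividing by this number. The resulting form of (\ref{MTconj}) is Corollary \ref{corMT}. For $F=\Q$ it overlaps with \cite{dS,BH}.

We prove nothing for primes $\ell$ which fail (\ref{hyp}), in particular for $\ell=2$. When some $q_\p$ is an $\ell$-th power, we do not in general obtain the divided congruence.

\subsection{Tate periods in Hecke algebras}
The main step is an integral form of the formula of Greenberg and Stevens. The group $F_\p^\times$ maps to a Hecke algebra of infinite level at $S$, by a character $u$ which combines the $U_\p$ and diamond operators. We show (Theorem \ref{relation}) that $u(q_\p)-1$ lies in the product of the augmentation ideal of $u$ and the prime ideal of $E$. This holds whether or not $\p$ divides $\ell$. The relation gives an operator of degree $-1$ on the cohomology of the torus $\prod_{\p\in S}F_\p^\times$ with coefficients in a Hecke module. That cohomology vanishes in degree $r+1$, and the leading term formula follows. No Euler system, multiplicity one theorem modulo $\ell$, or non-vanishing of $L$-values is needed.

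Several ingredients are borrowed. The cup product argument in Theorem \ref{relation} is that of \cite{GS}, and the use of tame diamond operators as a deformation is de Shalit's. The cocycles which compute leading terms come from \cite{Da,Sp,DS,BG2}, and their relation with families of principal series was exploited in \cite{GR}. Operators of a similar kind on the cohomology of arithmetic groups appear in \cite{HT}.

\section{Preliminaries}
\subsection{Notation}
Throughout, $\ell$ is an odd prime and $F$ is a totally real field of degree $d$, with integers $\OO$, finite adeles $\A$ and totally positive elements $F_+^\times$. For a prime $\p$ we have $F_\p$, $\OO_\p$ and a uniformiser $\varpi_\p$. Let $G=\PGL_2$, acting on $\PP^1$ by M\"obius transformations, and write
$$[x,a]=\begin{pmatrix}x&a\\0&1\end{pmatrix}.$$
We identify $T=\{[x,0]\}$ with $\mathbb{G}_m$, and put $U=\{[1,a]\}$.

Fix a set of primes $S=\{\p_1,\dots,\p_r\}$ with $r\geq1$. We write $G_S$, $T_S$, $\PP^1_S$ for the products over $S$ of the $F_\p$-points, $T_S^0$, $U_S^0$ for the products of the $\OO_\p$-points, and $\OO_S=\prod_{\p\in S}\OO_\p$. All representations are smooth $\Z_\ell$-linear representations. Their cohomology is computed with locally constant inhomogeneous cochains.

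\subsection{Cohomology of the torus}\label{torus}
Let $V$ be a representation of $T_S$. For $x\in T_S$ and an $(n+1)$-cochain $c$, put
$$(h_xc)(t_1,\dots,t_n)=\sum_{i=0}^n(-1)^ic(t_1,\dots,t_i,x,t_{i+1},\dots,t_n),$$
and let $h_x$ be zero on $0$-cochains. This is the usual homotopy attached to a central element. It is natural in $V$ and satisfies
\begin{equation}\label{homotopy}
dh_x+h_xd=x-1.
\end{equation}
If $\eta$ is a homomorphism on $T_S$, viewed as a $1$-cocycle with trivial coefficients, the definition gives
\begin{equation}\label{leibniz}
h_x(\eta\cup c)=\eta(x)\,xc-\eta\cup h_xc.
\end{equation}
Cochains on $F_\p^\times$ are regarded as cochains on $T_S$ by means of the projection.

Suppose that $H^i(T_S^0,V)=0$ for $i>0$. Since $T_S/T_S^0=\Z^r$, we have
\begin{equation}\label{top}
H^i(T_S,V)=0\quad(i>r),\qquad H^r(T_S,V)\cong(V^{T_S^0})_{T_S}.
\end{equation}
We fix the sign of this isomorphism as follows. If $a_i$ is a $1$-cocycle on $F_{\p_i}^\times$ with values in $V_i$ which vanishes on $\OO_{\p_i}^\times$, and $\bigotimes V_i\to V$ is $T_S$-equivariant, then $a_1\cup\dots\cup a_r$ corresponds to the image of $\bigotimes a_i(\varpi_{\p_i})$.

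\subsection{The Steinberg representation}\label{steinberg}
Let $\St_\p$ be the module of locally constant functions $\PP^1(F_\p)\to\Z_\ell$ modulo constants, and let $\St_S=\bigotimes_{\p\in S}\St_\p$. Let $M$ be a representation of $F_\p^\times$. Choosing representatives which vanish at $\infty$, we identify $\St_\p\otimes M$ with the locally constant compactly supported functions $F_\p\to M$, with action $(tf)(x)=t\cdot f(x/t)$. We regard this as a submodule of the module of all functions $F_\p^\times\to M$.

Suppose that the action on $M$ is trivial and that $\eta:F_\p^\times\to M$ is a locally constant homomorphism. The function
$$z_\eta(t)=(1-t)(\eta\one_{\OO_\p})$$
has bounded support and equals $\eta(t)$ near $0$. Hence $z_\eta$ is a $1$-cocycle with values in $\St_\p\otimes M$. These are the cocycles of \cite{Sp}. For $\eta=\ord_\p$ the cocycle vanishes on $\OO_\p^\times$, and its value at $\varpi_\p$ is $\one_{\varpi_\p\OO_\p}$.

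\subsection{Induced representations}\label{induced}
Let $B_S\subset G_S$ be the stabiliser of $0\in\PP^1_S$, that is, the group of lower triangular matrices. It maps to $T_S$ by taking the derivative at $0$. For a representation $V$ of $T_S$, let $\Ind V$ be the module of locally constant $f:G_S\to V$ with $f(gb)=b^{-1}f(g)$ for $b\in B_S$. The group $G_S$ acts by left translation. If $V=M$ has trivial action, $\Ind M$ consists of functions on $\PP^1_S$ and surjects onto $\St_S\otimes M$.

At each $\p\in S$, let $\sigma(x)\in G(F_\p)$ be the transformation $z\mapsto z+x$ if $x\in\OO_\p$, and $z\mapsto1/(z+x^{-1})$ otherwise. This gives a continuous section $\sigma:\PP^1_S\to G_S$ of $g\mapsto g(0)$. Let $\gamma(t,x)\in T_S$ be the image of $\sigma(x)^{-1}t\sigma(t^{-1}x)\in B_S$. Restriction to the section identifies $\Ind V$ with the locally constant functions $\PP^1_S\to V$, and
$$(tf)(x)=\gamma(t,x)f(t^{-1}x),\qquad\gamma(t_1t_2,x)=\gamma(t_1,x)\gamma(t_2,t_1^{-1}x).$$
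It follows that
$$(sc)(t_1,\dots,t_n)(x)=c\big(\gamma(t_1,x),\gamma(t_2,t_1^{-1}x),\dots,\gamma(t_n,(t_1\cdots t_{n-1})^{-1}x)\big)$$
is a map of cochain complexes. We obtain $s:H^n(T_S,V)\to H^n(T_S,\Ind V)$, natural in $V$.

\begin{lemma}\label{twoz}
Let $\eta_i:F_{\p_i}^\times\to M_i$ be locally constant homomorphisms to $\Z_\ell$-modules, and let $\bigotimes M_i\to M$ be a linear map. Then the image of $s(\eta_1\cup\dots\cup\eta_r)$ in $H^r(T_S,\St_S\otimes M)$ is $2^rz_{\eta_1}\cup\dots\cup z_{\eta_r}$.
\end{lemma}
\begin{proof}
The formula for $s$ is compatible with cup products, so we may take $r=1$. Let $\delta(x)$ be the derivative of $\sigma(x)$ at $0$. It is $1$ for $x\in\OO_\p$ and $-x^2$ for the other $x\in F_\p$, and $\gamma(t,x)=t\delta(x/t)/\delta(x)$. As $\ell$ is odd, $\eta(-1)=0$, so $\eta\circ\delta=2\eta-2\eta\one_{\OO_\p}$ on $F_\p^\times$. Therefore
$$\eta(\gamma(t,\cdot))=\eta(t)+(t-1)(\eta\circ\delta)=2z_\eta(t)-\eta(t),$$
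and the last term is a constant function.
\end{proof}

Now let $V$ be a representation of $G_S$. The monoid $\prod_{\p\in S}(\OO_\p\smallsetminus0)$ acts on $V^{U_S^0}$ by the Hecke operators
$$u(x)=\sum_{a\in\OO_S/x\OO_S}[x,a].$$
Let $J\subset V^{U_S^0}$ be an increasing union of finite submodules on which all the $u(x)$ act bijectively. Then $u$ extends to an action of $T_S$ on $J$, and this is the action which we always use on $J$. The next proposition is a case of Emerton's adjunction for ordinary parts \cite{EmOrd} at primes dividing $\ell$, and of Bernstein's second adjunction at the other primes. We give a proof which covers both.

\begin{proposition}\label{adjunction}
There is a $G_S$-equivariant map $\Phi:\Ind J\to V$, natural in the pair $(V,J)$. If $j\in J$ is fixed by all the $u(x)$, then $\Phi(\one_{\OO_S}j)=j$.
\end{proposition}
\begin{proof}
First let $S=\{\p\}$, and put $t=[\varpi_\p,0]$. An element $f\in\Ind J$ has open stabiliser, and its values lie in a finite $T_S$-stable submodule $J'$. Choose $m\ge1$ such that $J'$ is fixed by the lower unipotent matrices congruent to $1$ modulo $\p^m$.

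Let $\Omega\subset G_S$ be a compact set which contains $1$ and is right invariant under $G(\OO_\p)$, and put $\Omega_n=\bigcup_{k\geq n}\Omega t^k$. Consider the sums
$$\sum_ig_if(g_i)\in V,\qquad\text{where }g_i\in\Omega_n\text{ and }\PP^1(F_\p)=\coprod_ig_i(\OO_\p).$$
Such partitions exist for every $n$. We claim that for $n$ large, depending on $f$ and $\Omega$, all these sums are equal.

For $n$ large, $g\in\Omega_n$ and $\nu\in U_S^0$, the element $g\nu g^{-1}$ stabilises $f$, so $f(g\nu)=f(g)$. Hence
$$\sum_{a\in\OO_\p/\p}g[\varpi_\p,a]\,f(g[\varpi_\p,a])=g\sum_a[\varpi_\p,a]\,u(\varpi_\p)^{-1}f(g)=gf(g).$$
The elements $g[\varpi_\p,a]$ again lie in $\Omega_n$, so a sum is unchanged by subdividing one of its balls. For $n$ large the balls $g(\OO_\p)$ are small, so any two are nested or disjoint, and any two partitions have a common subdivision.

It remains to compare $g,g'\in\Omega_n$ with $g(\OO_\p)=g'(\OO_\p)$. The element $g^{-1}g'$ lies in the Iwahori subgroup, and it equals $t^{-k}\omega t^{k'}$ with $k,k'\geq n$ and $\omega\in\Omega^{-1}\Omega$. The function $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto c^2/(ad-bc)$ on $G_S$ is bounded on $\Omega^{-1}\Omega$, and it is multiplied by $\varpi_\p^{k+k'}$ on passing from $\omega$ to $g^{-1}g'$. For $n$ large we can therefore write $g^{-1}g'=\nu b$, where $\nu\in U_S^0$ and $b\in B_S$ has unit diagonal entries and lower left entry in $\p^m$. The action of $b$ on $J'\subset V$ agrees with its action through $T_S$. Thus $g'f(g')=g\nu f(g\nu)=gf(g)$, which proves the claim.

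Define $\Phi(f)$ to be the common value. It is unchanged on enlarging $\Omega$, and is natural in $(V,J)$. It is equivariant because a translate of a partition is again a partition, for a larger $\Omega$. Finally, $\Phi(\one_{\OO_\p}j)=u(\varpi_\p^n)j=j$.

For general $S$ we use products of partitions. The same argument shows that the sum is unchanged when the partition is altered at one prime.
\end{proof}

\section{Hilbert modular varieties and modular elements}
\subsection{Modular elements}\label{elements}
For a compact open subgroup $K\subset G(\A)$, put
$$Y_K=G(F)\backslash\big((\C-\R)^d\times G(\A)/K\big).$$
Let $E/F$ be a modular elliptic curve of conductor $\n$, with split multiplicative reduction at each $\p\in S$. Write $q_\p$ for its Tate period and $n_\p=\ord_\p(q_\p)$. From now on we assume (\ref{hyp}). Fix a class
$$\phi\in H^d_c(Y_{K_0(\n)},\Z_\ell)$$
whose image in cohomology with $\Q_\ell$-coefficients is a non-zero eigenvector of the Hecke operators $T_v$, $v\nmid\n$, with eigenvalues $a_v(E)$.

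For a non-zero ideal $\ff\subset\OO$, let $W(\ff)\subset\widehat\OO^\times$ be the group of units congruent to $1$ modulo $\ff$, and let
$$C(\ff)=F_+^\times\backslash\big(\R_{>0}^d\times\A^\times/W(\ff)\big).$$
This is a $d$-manifold, oriented by $\R_{>0}^d$, whose components are indexed by the narrow ray class group modulo $\ff$. Put $f=\prod_v\varpi_v^{\ord_v\ff}$. For $a\in\prod_{v\mid\ff}\OO_v^\times$, we regard $[f,a]$ as an element of $G(\A)$, and $a$ as an element of $\A^\times$, with trivial components away from $\ff$. There is a proper map
$$C(\ff)\to Y_{K_0(\n)},\qquad(y,x)\mapsto(iy,[x,0][f,1]).$$

\begin{definition}
Let $\Gamma$ be a finite abelian group and $\Psi:\A^\times/F_+^\times W(\ff)\to\Gamma$ a homomorphism. The \emph{modular element} is
$$\Theta_\ff(\Psi)=\int_{C(\ff)}\Psi(x)\,\phi\ \in\Z_\ell[\Gamma].$$
\end{definition}

These are the usual modular elements \cite{Man,BG1}. If $\chi$ is a character of $\Gamma$ and $\chi\circ\Psi$ has conductor $\ff$, then $\chi(\Theta_\ff(\Psi))$ is the product of $L(E,\chi\circ\Psi,1)$, a Gauss sum, and a constant depending only on $\phi$ and the signs of $\chi\circ\Psi$. We will not use this fact.

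For $F=\Q$ and $\ff=(M)$, the images of the components of $C(\ff)$ are the paths from $-a/M$ to $i\infty$. If $\ell^2\nmid\n$, the modular symbol normalised by the N\'eron period is a permissible choice of $\phi$, by the irreducibility of $E[\ell]$ and Mazur's theorem on the Manin constant \cite{Maz}. This choice gives the element $\theta_M$ of the introduction.

\subsection{Cohomology at infinite level}
Fix $\ff$, divisible by every prime in $S$, and fix $\Psi$. Since $F$ does not contain the $\ell$-th roots of unity, we can choose a prime $v_0\notin S$ with $v_0\nmid\ell$ and $\mathbf{N}v_0\not\equiv1\bmod\ell$. Let $\Sigma$ be the set of primes dividing $\ell\n\ff v_0$.

By a \emph{level} we mean an open subgroup $K\subset\prod_{v\in\Sigma}G(\OO_v)$ whose projection to $G(\OO_{v_0})$ has pro-order prime to $\ell$. In forming $Y_K$ we use $G(\OO_v)$ at the primes outside $\Sigma$. The isotropy groups of $Y_K$ then have order prime to $\ell$, so they may be ignored in cohomology with $\Z_\ell$-module coefficients. Let $\m$ be the maximal ideal $(\ell,T_v-a_v(E))$ of $\Z_\ell[T_v:v\notin\Sigma]$.

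\begin{proposition}\label{vanishing}
For every level $K$ and every $i\neq d$ we have $H^i_c(Y_K,\F_\ell)_\m=0$.
\end{proposition}
\begin{proof}
If $F=\Q$, then $H^0_c=0$, and the systems of eigenvalues in $H^2_c$ have reducible Galois representations. Suppose $F\ne\Q$. We use the main theorem of Caraiani and Tamiozzo \cite{CT}: for $\ell>2$, the $\F_\ell$-cohomology of the Hilbert modular variety for $\GL_2/F$ of any neat level, with or without compact supports, is concentrated in degree $d$ after localising at a maximal ideal whose Galois representation has non-solvable image.

Shrinking $K$ at $v_0$ replaces it by a subgroup of index prime to $\ell$. We may therefore assume that $Y_K$ is a manifold, and is the quotient of such a variety by a free action of a finite group of central ideles. The Hochschild--Serre spectral sequence shows that $H^i(Y_K,\F_\ell)_\m$ and $H_c^i(Y_K,\F_\ell)_\m$ vanish for $i<d$. The $T_v$ are self-adjoint on $Y_K$, so Poincar\'e duality gives the result for $i>d$.
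\end{proof}

It follows that $H^d_c(Y_K,\Z_\ell)_\m$ is torsion free, and that its formation commutes with tensor products of the coefficients. Put
$$H=\varinjlim_KH^d_c(Y_K,\Z_\ell)_\m.$$
This is a torsion free representation of $\prod_{v\in\Sigma}G(F_v)$. We again write $\phi$ for the image of $\phi$ in $H$. The following lemma is the counterpart of results of Emerton \cite[Proposition 5.3.15]{EmLG} for modular curves and of Newton \cite[\S5]{New} for Shimura curves.

\begin{lemma}\label{acyclic}
Let $K$ be a level and $M$ a representation of $K$ which is finitely generated over $\Z_\ell$. Then $H^d_c(Y_K,M)_\m=(H\otimes M)^K$, and $H^i(K',H\otimes M)=0$ for all $i>0$ and all closed subgroups $K'\subset K$.
\end{lemma}
\begin{proof}
By Proposition \ref{vanishing} and the Hochschild--Serre spectral sequence,
$$H^i(K,H\otimes M)=H^{d+i}_c(Y_K,M)_\m\qquad(i\geq0).$$
To see that the right hand side vanishes for $i>0$, we may assume that $M$ is finite, by Nakayama's lemma. Passing to a subgroup of index prime to $\ell$, we may assume that $K$ acts on $M$ through an $\ell$-group. Then $M$ is a successive extension of copies of $\F_\ell$, and Proposition \ref{vanishing} applies. The cohomology of $K'$ is the direct limit of the cohomology of the open subgroups of $K$ containing it.
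\end{proof}

\subsection{Integration over the torus}\label{integration}
Let $\ff'$ be the prime-to-$S$ part of $\ff$, with corresponding idele $f'$. Put $A=\Z_\ell[\Gamma]$. For $\p\in S$ let $I_\p\subset A$ be the ideal generated by the $\Psi(x)-1$ with $x\in F_\p^\times$, and set
$$I=\sum_{\p\in S}I_\p,\qquad I_S=\prod_{\p\in S}I_\p,\qquad\overline A=A/I.$$
Thus $\overline A$ is the group ring of the quotient of $\Gamma$ by the groups $\Psi(F_\p^\times)$, $\p\in S$. Let $\overline\Psi$ be the composite of $\Psi$ with this quotient map. We abbreviate
$$\Theta=\Theta_\ff(\Psi)\in A,\qquad\Theta'=\Theta_{\ff'}(\overline\Psi)\in\overline A.$$

Write $G_v(e)\subset G(\OO_v)$ for the principal congruence subgroup modulo $v^e$. Choose $e\geq1$ so large that $K_1^S=\prod_{v\in\Sigma\smallsetminus S}G_v(e)$ fixes all the vectors $[f',a]\phi$, and that $\Psi$ is trivial on $T\cap K_1^S$. Put $K^S=\prod_{v\in\Sigma\smallsetminus S}T(\OO_v)G_v(e)$, and extend $\Psi$ to $K^S$ by making it trivial on $K_1^S$. The factor of $K^S$ at $v_0$ has pro-order prime to $\ell$.

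For a finitely generated $A$-module $M$, let $T_S\times K^S$ act on $M$ through $\Psi$, and put
$$H(M)=(H\otimes M)^{K^S}.$$
This is a representation of $T_S$. If $M$ is an $\overline A$-module we let $G_S$ act trivially on $M$, and then $H(M)$ is a representation of $G_S$. By Lemma \ref{acyclic}, applied to $K^S$ and $T_S^0K^S$, we have $H^i(T_S^0,H(M))=0$ for $i>0$.

An element of $H(M)^{T_S^0}$ is fixed by a level of the form $K=K^ST_S^0\prod_{\p\in S}G_\p(e')$, and so defines a class in $H^d_c(Y_K,M)$. Pull this class back along
$$C(\OO)\to Y_K,\qquad(y,x)\mapsto(iy,[x,0]).$$
Multiplication by $\Psi(x)$ trivialises the resulting local system on $C(\OO)$, and integration gives an element of $M$ which is independent of $e'$. We have defined a map
$$Z:H(M)^{T_S^0}\to M,$$
natural in $M$. It is invariant under $T_S$, since $T_S$ acts on $C(\OO)$ by orientation preserving translations. By (\ref{top}) we may also regard it as a natural map
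$$Z:H^r(T_S,H(M))\to M.$$

The automorphic representation of $E$ is the Steinberg representation at each $\p\in S$, with new vector $\one_{\OO_\p}$. As $H$ is torsion free and $\one_{\OO_S}$ generates $\St_S$, there is a $G_S$-equivariant map $\iota_0:\St_S\to H$ with $\iota_0(\one_{\OO_S})=\phi$. Define
$$\iota:\St_S\otimes M\to H(M),\qquad\iota(w\otimes m)=\sum_{a\in(\OO/\ff')^\times}[f',a]\iota_0(w)\otimes\Psi(a)m.$$
This map is natural in $M$ and $T_S$-equivariant. It is $G_S$-equivariant when $M$ is an $\overline A$-module.

\begin{lemma}\label{thetaZ}
Taking $M=A$ and $M=\overline A$ respectively, we have
$$\Theta=Z\iota\Big(\bigotimes_{\p\in S}\Psi\one_{\OO_\p^\times}\Big),\qquad\Theta'=Z\iota(\one_{\OO_S}).$$
If $\Psi$ is unramified at some of the primes in $S$, then replacing $\Psi\one_{\OO_\p^\times}$ by $\one_{\OO_\p}$ at those primes in the first formula has the effect of removing them from $\ff$.
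\end{lemma}
\begin{proof}
In $\St_\p$ we have $[\varpi_\p^k,a]\one_{\OO_\p}=\one_{a+\varpi_\p^k\OO_\p}$. In each case, therefore, the vector to which $Z$ is applied is
$$\sum_{a\in(\OO/\fg)^\times}[g,a]\phi\otimes\Psi(a),$$
where $\fg$ is the relevant modulus and $g$ its idele. This is the sum of the translates of $[g,1]\phi\otimes1$ under $\widehat\OO^\times/W(\fg)$, which is the Galois group of $C(\fg)\to C(\OO)$. After inverting $\ell$, its integral over $C(\OO)$ is thus the integral of $[g,1]\phi\otimes1$ over $C(\fg)$, which is the modular element. Both $A$ and $\overline A$ are torsion free, so the lemma follows.
\end{proof}

\section{Tate periods and Hecke algebras}
\subsection{Hecke algebras}\label{hecke}
For $m\geq1$ let $K_1(m)\subset G_S$ be the product over $\p\in S$ of the images of the groups
$$\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL_2(\OO_\p):c\equiv0,\ a\equiv d\bmod\p^m\right\}.$$
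The intersection of the $K_1(m)$ is $U_S^0$. The operators $T_v$ ($v\notin\Sigma$) and $u(x)$ generate a commutative algebra of endomorphisms of the finite free $\Z_\ell$-module $L_m=H^{K_1(m)K_1^S}$. This algebra acts on $\phi$ by a character $\lambda$, with $\lambda(T_v)=a_v(E)$ and $\lambda(u(x))=1$.

Let $\T_m$ be its localisation at the maximal ideal containing $\ker\lambda$. It acts faithfully on a direct summand $L_m'$ of $L_m$. Put $\T=\varprojlim_m\T_m$. This is a local ring, with a homomorphism $u:T_S\to\T^\times$ which is trivial modulo the maximal ideal. Let $\mathscr P_m\subset\T_m$ and $\mathscr P\subset\T$ be the kernels of $\lambda$.

The non-cuspidal part of the cohomology of $Y_K$ has reducible Galois representations \cite{Ha}. Hence $L_m\otimes\overline\Q_\ell$ is a direct sum of spaces of invariant vectors in cuspidal representations $\pi$ of $G$ of parallel weight two. Let $\rho_\pi$ be the Galois representation of $\pi$, normalised like a Tate module, so that its determinant is the cyclotomic character $\epsilon$. Since $E[\ell]$ is odd and irreducible, it is absolutely irreducible. By \cite{Ca2} the $\rho_\pi$ are therefore interpolated by a continuous representation
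$$\rho:\Gal(\overline F/F)\to\GL_2(\T_m),$$
defined over the subalgebra generated by the $T_v$, and $\lambda\circ\rho$ is isomorphic to the Tate module of $E$.

Fix $\p\in S$ and write $\Gal_\p=\Gal(\overline F_\p/F_\p)$. We normalise local class field theory so that uniformisers correspond to arithmetic Frobenius elements, and regard $u|_{F_\p^\times}$ as a character of $\Gal_\p$.

\begin{lemma}\label{ordinary}
For all $\sigma,\tau\in\Gal_\p$ we have, in $M_2(\T_m)$,
$$\big(\rho(\sigma)-\epsilon(\sigma)u(\sigma)^{-1}\big)\big(\rho(\tau)-u(\tau)\big)=0.$$
\end{lemma}
\begin{proof}
It suffices to check this on the contribution of each $\pi$ to $L_m'\otimes\overline\Q_\ell$, and for $\sigma,\tau$ in the Weil group. A subspace of $\pi_\p^{U(\OO_\p)}$ on which $u(\varpi_\p)$ is invertible injects into the Jacquet module, and there $u(x)$ becomes $|x|^{-1}[x,0]$. So $\pi_\p$ is not supercuspidal. If it is the twist of the Steinberg representation by a character $\nu$, then $\nu^2=1$ and $u$ acts by $\nu$. Otherwise $\pi_\p$ is the irreducible normalised induction of a pair $(\mu,\mu^{-1})$, and the eigencharacters of $u$ on the two-dimensional Jacquet module are $\mu^{\pm1}|\cdot|^{-1/2}$.

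The identity is clear on an eigenspace of $u$ if $\rho_\pi|_{\Gal_\p}$ has a stable line with character $\epsilon u^{-1}$ and quotient $u$.

Suppose $\p\nmid\ell$, so that $\epsilon=|\cdot|^{-1}$. We use local--global compatibility \cite{Ca1,Ta}. In the Steinberg case $\rho_\pi|_{\Gal_\p}$ has a stable line with character $\epsilon\nu$ and quotient $\nu$. In the principal series case with $\mu\neq\mu^{-1}$, the action of $u$ is semisimple and $\rho_\pi|_{\Gal_\p}$ is the direct sum of the two characters $\mu^{\pm1}|\cdot|^{-1/2}$. There remains the case $\mu=\mu^{-1}$. Put $\nu=\mu|\cdot|^{-1/2}$, so that $\nu^2=\epsilon$. Inertia acts by scalars, and we can write
$$\rho_\pi(\sigma)=\nu(\sigma)(1+\ord_\p(\sigma)X),\qquad u(\sigma)=\nu(\sigma)(1+\ord_\p(\sigma)Y),$$
where $X$ and $Y$ have square zero. They commute, as they act on different tensor factors. The product in the lemma is then a multiple of $(X+Y)(X-Y)=0$.

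Suppose $\p\mid\ell$. At most one of the eigenvalues of $u(\varpi_\p)$ on the Jacquet module is a unit, so $u$ acts by a character with unit values. By \cite{Sk}, $\rho_\pi|_{\Gal_\p}$ is potentially semistable with Hodge--Tate weights $0,1$ at every embedding, and its Weil--Deligne representation corresponds to $\pi_\p$. This Weil--Deligne representation has the constituent $u$, so the Newton and Hodge polygons coincide. By weak admissibility, $\rho_\pi|_{\Gal_\p}$ has a stable line with character $\epsilon u^{-1}$ and quotient $u$.
\end{proof}

\begin{theorem}\label{relation}
Let $x_1,\dots,x_k\in F_\p^\times$ generate $F_\p^\times/(F_\p^\times)^\ell$. There are $t_1,\dots,t_k\in\mathscr P$ such that
$$u(q_\p)-1=\sum_jt_j\,(u(x_j)-1)\quad\text{in }\T.$$
\end{theorem}
\begin{proof}
By compactness it is enough to solve this equation in each $\T_m$. Put $\mathfrak b=\sum_j(u(x_j)-1)\mathscr P_m$. The group $F_\p^\times$ acts on $\mathscr P_m/\mathfrak b$ through a pro-$\ell$ group, and the $x_j$ act trivially. Hence the whole group acts trivially.

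By Tate's uniformisation we can choose a basis of $\rho$ such that
$$\lambda\circ\rho|_{\Gal_\p}=\begin{pmatrix}\epsilon&b\\0&1\end{pmatrix},$$
where $b:\Gal_\p\to\Z_\ell(1)$ is a Kummer cocycle of $q_\p$. Put $N(\sigma)=u(\sigma)^{-1}\rho(\sigma)-1$. By Lemma \ref{ordinary},
$$N(\sigma\tau)=N(\sigma)+u(\sigma)^{-1}\rho(\sigma)N(\tau)=N(\sigma)+\epsilon(\sigma)u(\sigma)^{-2}N(\tau).$$
The upper right entry of $N$ is $b+b'$, where $b'$ takes values in $\mathscr P_m$. Subtracting the cocycle relation for $b$ gives
\begin{equation}\label{cochain}
b'(\sigma\tau)=b'(\sigma)+\epsilon(\sigma)u(\sigma)^{-2}b'(\tau)+(u(\sigma)^{-2}-1)\epsilon(\sigma)b(\tau).
\end{equation}

Let $\xi:\mathscr P_m/\mathfrak b\to\Q_\ell/\Z_\ell$ be any $\Z_\ell$-linear map. Since $u$ acts trivially on $\mathscr P_m/\mathfrak b$, the function $\chi(x)=\xi(u(x)^{-2}-1)$ is a character of $F_\p^\times$ of finite order. Applying $\xi$ to (\ref{cochain}) shows that $\chi\cup b$ is the coboundary of $-\xi\circ b'$. By local class field theory, the invariant of $\chi\cup b\in H^2(\Gal_\p,\Q_\ell/\Z_\ell(1))$ is $\pm\chi(q_\p)$. Thus $\chi(q_\p)=0$.

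As $\xi$ was arbitrary, $u(q_\p)^{-2}-1\in\mathfrak b$. Finally, $u(q_\p)+1$ is a unit because $\ell$ is odd, so $u(q_\p)-1\in\mathfrak b$.
\end{proof}

\subsection{Operators on cohomology}\label{operators}
In this subsection $M$ is a finite $\overline A$-module. The module $H(M)^{U_S^0}$ is the union of the finite Hecke stable submodules $H(M)^{K_1(m)}$, and by Lemma \ref{acyclic} these are contained in $L_m\otimes M$. Let
$$J(M)\subset H(M)^{U_S^0}$$
be the direct summand on which all the $u(x)-1$ are locally nilpotent. It is a $\T$-module, and the pair $(H(M),J(M))$ satisfies the hypotheses of Proposition \ref{adjunction}.

Apply Lemma \ref{acyclic} to $U_S^0K^S$ and $T_S^0U_S^0K^S$. It shows that $M\mapsto J(M)$ is exact and that $H^i(T_S^0,J(M))=0$ for $i>0$. By (\ref{top}),
\begin{equation}\label{Jvanish}
H^{r+1}(T_S,J(M))=0.
\end{equation}

There is a natural map
$$\phi_*:M\to J(M),\qquad m\mapsto\iota(\one_{\OO_S}\otimes m).$$
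It is $T_S$-equivariant for the trivial action on $M$, and its image is killed by $\mathscr P$.

For each $i$, fix a relation as in Theorem \ref{relation} at the prime $\p_i$, and define an operator on cochains with values in $J(M)$ by
$$D_i=h_{q_{\p_i}}-\sum_jt_jh_{x_j}.$$
By (\ref{homotopy}) and Theorem \ref{relation} we have $dD_i+D_id=0$. So $D_i$ induces maps $H^{n+1}(T_S,J(M))\to H^n(T_S,J(M))$, natural in $M$. Since the $t_j$ kill the image of $\phi_*$,
\begin{equation}\label{Dphi}
D_i\,\phi_*=\phi_*\,h_{q_{\p_i}}\quad\text{on }H^*(T_S,M).
\end{equation}

\begin{proposition}\label{injective}
Suppose that no $q_\p$, $\p\in S$, is an $\ell$-th power in $F_\p$. Then
$$D=D_r\circ\dots\circ D_1:H^r(T_S,J(M))\to H^0(T_S,J(M))$$
is injective for every finite $\overline A$-module $M$.
\end{proposition}
\begin{proof}
Suppose first that $\ell M=0$. Choose homomorphisms $\eta_i:F_{\p_i}^\times\to\F_\ell$ with $\eta_i(q_{\p_i})=1$. By (\ref{leibniz}),
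$$D_i(\eta_i\cup c)+\eta_i\cup D_ic=e_ic,\qquad D_i(\eta_k\cup c)+\eta_k\cup D_ic=0\quad(k\neq i),$$
where $e_i=u(q_{\p_i})-\sum_j\eta_i(x_j)t_ju(x_j)$. This element is a unit of $\T/\ell$, because the $t_j$ lie in the maximal ideal.

Let $c_0\in H^r(T_S,J(M))$ and put $c_i=D_ic_{i-1}$. By (\ref{Jvanish}), $\eta_k\cup c_0=0$ for all $k$. The second identity then shows inductively that $\eta_k\cup c_i=0$ for $k>i$. Hence the first identity gives $e_ic_{i-1}=\eta_i\cup c_i$. So $c_r=0$ implies $c_0=0$.

In general we use induction on the length of $M$. Let $0\to M'\to M\to M''\to0$ be exact, with the proposition known for $M'$ and $M''$, and suppose $Dc=0$. The image of $c$ in $H^r(T_S,J(M''))$ vanishes. As $J$ is exact, $c$ comes from a class $c'\in H^r(T_S,J(M'))$. The group $H^0(T_S,J(M'))$ injects into $H^0(T_S,J(M))$, so $Dc'=0$. Therefore $c'=0$.
\end{proof}

\begin{remark}
Suppose that $\p\nmid\ell$, $\mathbf N\p\equiv1\bmod\ell$ and $\ell\mid n_\p$, so that $E[\ell]$ is unramified at $\p$. The hypothesis on $q_\p$ then says that Frobenius does not act on $E[\ell]$ by a scalar, which is the condition familiar from Mazur's principle.
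\end{remark}

\section{Leading terms of modular elements}
\subsection{A cohomological formula}
For a finite $\overline A$-module $M$, let $P:H^r(T_S,M)\to M$ be $2^{-r}$ times the composite
\begin{multline*}
H^r(T_S,M)\xrightarrow{\phi_*}H^r(T_S,J(M))\xrightarrow{s}H^r(T_S,\Ind J(M))\\
\xrightarrow{\Phi}H^r(T_S,H(M))\xrightarrow{Z}M.
\end{multline*}
It is $\overline A$-linear and natural in $M$.

For $\p\in S$ we have a homomorphism
$$\chi_\p:F_\p^\times\to I_\p/I_\p^2,\qquad x\mapsto\Psi(x)-1.$$
The group $I_\p/I_\p^2$ is finite, and multiplication maps $\bigotimes_\p I_\p/I_\p^2$ onto $I_S/II_S$. So $I_S/II_S$ is a finite $\overline A$-module.

\begin{proposition}\label{leading}
\begin{enumerate}
\item For every finite $\overline A$-module $M$ and $m\in M$,
$$P(m\cdot\ord_{\p_1}\cup\dots\cup\ord_{\p_r})=\Theta'm.$$
\item The element $\Theta$ lies in $I_S$, and its image in $I_S/II_S$ is $P(\chi_{\p_1}\cup\dots\cup\chi_{\p_r})$.
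\end{enumerate}
\end{proposition}
\begin{proof}
Consider the two maps
$$\Ind M\xrightarrow{\phi_*}\Ind J(M)\xrightarrow{\Phi}H(M),\qquad\Ind M\to\St_S\otimes M\xrightarrow{\iota}H(M).$$
Both are $G_S$-equivariant. By Proposition \ref{adjunction} they agree on the functions $\one_{\OO_S}m$, which generate $\Ind M$, so they are equal. The naturality of $s$ and Lemma \ref{twoz} now give
\begin{equation}\label{Pz}
P(\eta_1\cup\dots\cup\eta_r)=Z\iota(z_{\eta_1}\cup\dots\cup z_{\eta_r}).
\end{equation}
For the class in (1), the right hand side is $Z\iota(\bigotimes_\p\one_{\varpi_\p\OO_\p}\otimes m)$, by \S\ref{torus} and \S\ref{steinberg}. This equals $\Theta'm$, by the $T_S$-invariance of $Z$ and Lemma \ref{thetaZ}.

For (2), let $F_\p^\times$ act on $A$ through $\Psi$. The function $\Psi:F_\p^\times\to A$ is then invariant, so
$$a_\p(t)=(1-t)(\Psi\one_{\OO_\p})=\Psi\cdot(\one_{\OO_\p}-\one_{t\OO_\p})$$
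is a cocycle with values in $\St_\p\otimes A$. It vanishes on $\OO_\p^\times$, and $a_\p(\varpi_\p)=\Psi\one_{\OO_\p^\times}$. By Lemma \ref{thetaZ},
$$\Theta=Z\iota(a_{\p_1}\cup\dots\cup a_{\p_r}).$$
Now $a_\p$ is cohomologous to the cocycle
$$b_\p(t)=a_\p(t)-(1-t)\one_{\OO_\p}=(1-t)\big((\Psi-1)\one_{\OO_\p}\big).$$
This takes values in $\St_\p\otimes I_\p$, and its reduction modulo $I_\p^2$ is $z_{\chi_\p}$. The cup product of the $b_\p$ therefore defines a class in $H^r(T_S,\St_S\otimes I_S)$. By the naturality of $Z\iota$ for the maps $I_S\to A$ and $I_S\to I_S/II_S$, we have $\Theta\in I_S$, and its image in $I_S/II_S$ is $Z\iota(z_{\chi_{\p_1}}\cup\dots\cup z_{\chi_{\p_r}})$. We conclude by (\ref{Pz}).
\end{proof}

\subsection{The refined exceptional zero formula}
We can now prove the main result. The notation is that of \S\ref{elements} and \S\ref{integration}.

\begin{theorem}\label{main}
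Let $E$ be a modular elliptic curve over a totally real field $F$, and let $\ell$ be a prime satisfying \textup{(\ref{hyp})}. Let $S$ be a non-empty set of primes of split multiplicative reduction, all dividing $\ff$. Then $\Theta\in I_S$, and the following hold.
\begin{enumerate}
\item We have
$$\Big(\prod_{\p\in S}n_\p\Big)\Theta\equiv\Theta'\prod_{\p\in S}(\Psi(q_\p)-1)\pmod{II_S}.$$
\item Suppose that no $q_\p$, $\p\in S$, is an $\ell$-th power in $F_\p$. Then there is an element $\Lambda\in\overline A$ such that
$$\Theta'=\Lambda\prod_{\p\in S}n_\p\qquad\text{and}\qquad\Theta\equiv\Lambda\prod_{\p\in S}(\Psi(q_\p)-1)\pmod{II_S}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Put $M=I_S/II_S$. Fix $i$ and write $\p=\p_i$. For $k\neq i$ let $\eta_k:F_{\p_k}^\times\to I_{\p_k}/I_{\p_k}^2$ be any continuous homomorphism, and consider
$$\omega=\eta_1\cup\dots\cup\eta_{i-1}\cup\ord_\p\cup\,\chi_\p\cup\eta_{i+1}\cup\dots\cup\eta_r\in H^{r+1}(T_S,M).$$
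By (\ref{Jvanish}) we have $\phi_*\omega=0$. Hence $\phi_*h_{q_\p}\omega=0$ by (\ref{Dphi}), and so $P(h_{q_\p}\omega)=0$. On the other hand, (\ref{leibniz}) gives
$$h_{q_\p}\omega=\pm\,\eta_1\cup\dots\cup\big(n_\p\chi_\p-\chi_\p(q_\p)\ord_\p\big)\cup\dots\cup\eta_r.$$
Thus the value of $P$ on a cup product is unchanged if $n_\p\chi_\p$ is replaced by $\chi_\p(q_\p)\ord_\p$ in the $i$-th place. Making this replacement for each $i$ in turn, we find
$$\Big(\prod_\p n_\p\Big)P(\chi_{\p_1}\cup\dots\cup\chi_{\p_r})=P\Big(\prod_\p\chi_\p(q_\p)\cdot\ord_{\p_1}\cup\dots\cup\ord_{\p_r}\Big).$$
By Proposition \ref{leading} this is the required congruence.

(2) For a finite $\overline A$-module $M$, put
$$\ev=h_{q_{\p_r}}\circ\dots\circ h_{q_{\p_1}}:H^r(T_S,M)\to M.$$
If $\eta_i$ is a homomorphism on $F_{\p_i}^\times$, then $\ev(\eta_1\cup\dots\cup\eta_r)=\prod_i\eta_i(q_{\p_i})$. By (\ref{Dphi}) we have $D\phi_*=\phi_*\ev$. Proposition \ref{injective} then shows that $\ker(\ev)\subset\ker(\phi_*)\subset\ker(P)$.

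Let $M_\infty=\overline A\otimes\Q_\ell/\Z_\ell$. Passing to the limit over its finite submodules $M$, we obtain two $\overline A$-linear maps
$$P,\ \ev:\varinjlim_MH^r(T_S,M)\to M_\infty$$
with $\ker(\ev)\subset\ker(P)$. The map $\ev$ is surjective, since it sends $m\cdot\ord_{\p_1}\cup\dots\cup\ord_{\p_r}$ to $(\prod n_\p)m$ and $M_\infty$ is divisible. Hence $P=\Lambda\circ\ev$ for an $\overline A$-linear endomorphism $\Lambda$ of $M_\infty$.

As $\overline A$ is a group ring, the Pontryagin dual of $M_\infty$ is free of rank one over $\overline A$. It follows that $\Lambda\in\overline A$, and that every finite $\overline A$-module embeds in a finite direct sum of copies of $M_\infty$. By naturality, $P=\Lambda\ev$ for every finite $\overline A$-module. Part (1) of Proposition \ref{leading} now gives $\Theta'=\Lambda\prod n_\p$, and part (2) gives the congruence for $\Theta$.
\end{proof}

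Finally we specialise to the situation considered by Mazur and Tate. Let $I_\Gamma$ be the augmentation ideal of $\Z_\ell[\Gamma]$. Let $\theta_0\in\Z_\ell$ be the modular element for the trivial group and the modulus $\OO$, that is, the algebraic part of $L(E,1)$ with respect to $\phi$.

\begin{corollary}\label{corMT}
Assume \textup{(\ref{hyp})}, and suppose that the set $S$ of prime divisors of $\ff$ consists of $r$ primes of split multiplicative reduction. Then $\Theta\in I_\Gamma^r$ and
$$\Big(\prod_{\p\in S}n_\p\Big)\Theta\equiv\theta_0\prod_{\p\in S}(\Psi(q_\p)-1)\pmod{I_\Gamma^{r+1}}.$$
Suppose in addition that $\theta_0/\prod n_\p\in\Z_\ell$, and that $q_\p$ is not an $\ell$-th power for any $\p\in S$ with $\p\mid\ell$ or $\mathbf N\p\equiv1\bmod\ell$. Then
$$\Theta\equiv\frac{\theta_0}{\prod_{\p\in S}n_\p}\prod_{\p\in S}(\Psi(q_\p)-1)\pmod{I_\Gamma^{r+1}}.$$
\end{corollary}
\begin{proof}
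The augmentation of $\Theta'$ is $\theta_0$, so the first assertions follow from Theorem \ref{main}(1).

For the last one, note that $\Z_\ell[\Gamma]/I_\Gamma^{r+1}$ depends only on the maximal $\ell$-quotient of $\Gamma$. We may therefore assume that $\Gamma$ is an $\ell$-group. Let $S_0$ be the set of $\p\in S$ with $\p\nmid\ell$ and $\mathbf N\p\not\equiv1\bmod\ell$, let $S_1=S\smallsetminus S_0$, and let $\ff_1$ be the $S_1$-part of $\ff$. For $\p\in S_0$ the character $\Psi$ is unramified at $\p$, and in $\St_\p\otimes A$ we have
$$\Psi\one_{\OO_\p^\times}=\one_{\OO_\p}-\Psi(\varpi_\p)^{-1}\,\varpi_\p\cdot\one_{\OO_\p}.$$
Lemma \ref{thetaZ} and the invariance of $Z$ give
$$\Theta=\Theta_{\ff_1}(\Psi)\prod_{\p\in S_0}(1-\Psi(\varpi_\p)^{-1}).$$
By Theorem \ref{main}(2) for the set $S_1$ (or trivially, if $S_1$ is empty),
$$\Theta_{\ff_1}(\Psi)\equiv\frac{\theta_0}{\prod_{\p\in S_1}n_\p}\prod_{\p\in S_1}(\Psi(q_\p)-1)\pmod{I_\Gamma^{|S_1|+1}}.$$
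The result follows, because $n_\p(1-\Psi(\varpi_\p)^{-1})\equiv\Psi(q_\p)-1$ modulo $I_\Gamma^2$ for $\p\in S_0$.
\end{proof}

\end{document}
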